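\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\G}{\mathsf{G}}
\newcommand{\Surj}{\mathsf{Surj}}
\newcommand{\Com}{\mathsf{Com}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Lie modules and integral homotopy type]{Modules over the derivatives of the identity\\ and integral homotopy type}
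\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ching attached to each based space $X$ a left module $M_X$ over the spectral Lie operad, and asked how much of $X$ this module retains. We prove that two simply connected finite complexes are homotopy equivalent if and only if their modules are equivalent, and that this remains true after passing to integral chains. A Lie algebra in symmetric sequences of chain complexes over $\Z$ is therefore a complete invariant of homotopy type. For an arbitrary connected finite complex we show that the module determines every $p$--completion. The proof combines van der Waerden's theorem with a construction of polynomial functions on the Ran space of the affine line in characteristic $p$.
\end{abstract}

\maketitle

\section*{Introduction}

Quillen showed that the rational homotopy type of a simply connected space is recorded by a differential graded Lie algebra \cite{quillen}. Away from the rationals, the role of the Lie operad passes to the operad $\partial_*I$ of Goodwillie derivatives of the identity functor, constructed by Ching \cite{ching} and Salvatore \cite{salvatore}. Heuts proved that its algebras in $T(n)$--local spectra model $v_n$--periodic homotopy theory \cite{heuts1}. Those models see one prime and one height at a time.

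Ching's paper also contains a construction that involves no localization. It attaches to a based space $X$ a left $\partial_*I$--module $M_X$, and it asks how much of the homotopy theory of $X$ survives in this module \cite[Introduction and Remark~8.10]{ching}. By the chain rule of Arone and Ching \cite{aroneching}, $M_X$ is the module of derivatives of the functor $E\mapsto X\wedge\Omega^\infty E$.

We show that the module determines the space. For simply connected finite complexes $X$ and $Y$ our main result (Theorem~\ref{thm:main}) is that
\[ X\simeq Y \quad\Longleftrightarrow\quad M_X\simeq M_Y \quad\Longleftrightarrow\quad \Z\otimes M_X\simeq \Z\otimes M_Y. \]
The operad $\Z\otimes\partial_*I$ is the ordinary Lie operad up to a shift, so $\Z\otimes M_X$ is a differential graded version of a twisted Lie algebra in the sense of Barratt \cite{barratt}. Thus Lie algebras classify these complexes integrally, provided that we take them in symmetric sequences. Without simple connectivity we recover all the $p$--completions of $X$ (Corollary~\ref{cor:padic}).

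Koszul duality identifies $\Z\otimes M_X$ with the symmetric sequence that has a copy of the cochains of $X$ in every arity. It may look as though the $E_\infty$--algebra of cochains could be read off from this, after which Mandell's theorem \cite{mandell2} would finish the proof. However, the module does not identify the different copies with each other. A map of modules has a separate component $f_n$ in each arity, and these satisfy only a coherent form of
\[ f_{n+n'}(ab)=f_n(a)\,f_{n'}(b). \]
It can happen that no $f_n$ is even multiplicative (Example~\ref{ex:cp2}). We show that a suitable limit of the $f_n$ is nevertheless induced, at each prime, by a map of spaces (Theorem~\ref{thm:padic}).

The closest earlier result is Mandell's theorem. For simply connected finite complexes ours strengthens it, since the cochain algebra determines $\Z\otimes M_X$. Yuan \cite{yuan} and Horel \cite{horel} obtain fully faithful integral models by adding Frobenius or binomial structure to cochains, whereas we remove structure. The commutative model of Richter and Sagave \cite{rs} is also indexed by finite sets, but it has maps for all injections. These are exactly the identifications that are missing from $M_X$.

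\subsection*{Outline of the paper}
Section~\ref{sec:module} translates the problem by Koszul duality. In Section~\ref{sec:limit} we use van der Waerden's theorem to choose a limit $c_\infty$ of the maps induced by the $f_n$ on cohomology.

The $p$--adic argument occupies the next two sections. In Section~\ref{sec:ring} we build an $E_\infty$--ring over which the $f_n$ can be averaged to a map of algebras. The main point is that this ring is large enough (Proposition~\ref{prop:lambda}), and this rests on a property of polynomials in characteristic $p$. In Section~\ref{sec:padic} we combine several averages to realize $c_\infty$.

Rationally those polynomials do not exist. In Section~\ref{sec:rational} we use instead an explicit alternating word in the $f_n$ and their inverses, together with a theorem of Campos, Petersen, Robert-Nicoud and Wierstra. In Section~\ref{sec:integral} we show that the rational and $p$--adic equivalences are close enough to be assembled into an integral one.

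\subsection*{Future work}
Our theorem classifies objects and does not give a fully faithful functor. We leave three questions open.
\begin{itemize}
\item Does the integral statement hold for nilpotent complexes, or for infinite ones?
\item Do finitely many arities of $M_X$ suffice, with a bound that depends only on the dimension of $X$?
\item Which left $\partial_*I$--modules have the form $M_X$?
\end{itemize}

\section{The module of a space and its Koszul dual}\label{sec:module}

We work in $\infty$--categories, so modules, tensor products, limits and bar constructions are all derived. An \emph{algebra} over a commutative ring $k$ is a nonunital $E_\infty$--$k$--algebra. A unital one is called an \emph{$E_\infty$--ring} over $k$. For a space $Z$ we write $k[Z]$ and $C^*(Z;k)$ for its chains and cochains. We put $\N=\{0,1,\dots\}$ and $\N_+=\N\setminus\{0\}$.

Throughout, $X$ and $Y$ are connected finite based complexes, and their homology and cohomology are reduced. Their reduced integral cochain algebras are $A$ and $B$ respectively, and $A_k=A\otimes k$, $B_k=B\otimes k$.

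\begin{definition}
Let $\G$ be the groupoid of nonempty finite sets and bijections. It is a nonunital $E_\infty$--monoid under disjoint union. A \emph{symmetric sequence} is a functor from $\G$ to $k$--modules. A left module over the commutative operad $\Com$ is the same thing as an algebra for the Day convolution of symmetric sequences.

The constant sequence $\underline{k}$ is the free algebra on a copy of $k$ in arity one. More generally, the algebra $A$ gives the constant left $\Com$--module $\underline{A}=A\otimes\underline{\Z}$.
\end{definition}

Dually, the diagonal of $X$ makes the constant sequence $\underline{\Sigma^\infty X}$ a left comodule over the commutative cooperad $\underline{S}$. Ching's module is the cobar construction
\[ M_X:=\Omega(\mathbf{1},\underline{S},\underline{\Sigma^\infty X}), \]
a left module over $\partial_*I=\Omega(\underline{S})$. Here $\mathbf 1$ is the unit symmetric sequence.

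\begin{prop}\label{prop:koszul}
Maps of left $\Z\otimes\partial_*I$--modules $\Z\otimes M_Y\to\Z\otimes M_X$ correspond to maps of left $\Com$--modules $\underline{A}\to\underline{B}$. Equivalences correspond to equivalences.
\end{prop}
\begin{proof}
The cobar construction is a finite limit in each arity and $X$ is finite. Hence $\Z\otimes M_X$ is the termwise dual of the left comodule $\mathrm{Bar}(\mathbf{1},\Com,\underline{A})$. Termwise duality is an anti-equivalence on termwise perfect sequences. It respects the composition product, which is a finite sum of tensor products in each arity. Finally, for any reduced operad $P$ of $\Z$--modules, $\mathrm{Bar}(\mathbf{1},P,-)$ is an equivalence from left $P$--modules to left $\mathrm{Bar}(P)$--comodules, in symmetric sequences with no arity zero term. This is a case of Heuts's theorem \cite[Theorem~14.17]{heuts2}; see also \cite[Section~3]{blans}.
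\end{proof}

From now on we fix such a map $f\colon\underline{A}\to\underline{B}$, with component $f_n\colon A\to B$ in arity $n$. Let
\[ V_N:=\Hom\big(H^*(X;\Z/N),H^*(Y;\Z/N)\big) \]
be the finite group of degree-preserving homomorphisms. Then $f_n$ determines a point $f_n^*$ of the compact metrizable space $V:=\prod_N V_N$.

\begin{example}\label{ex:cp2}
Multiplying the generator of $\underline{\Z}$ by $2$ gives an endomorphism of $\underline{A}$ with $f_n=2^n$. If $X=\mathbb{CP}^2$, then none of these maps respects the integral cup product.
\end{example}

\section{The limit of a map of modules}\label{sec:limit}

In this section we find arities in which the maps $f_n^*$ behave regularly under addition. For nonzero $a\in\N^m$, let $\ell(a)$ be its first nonzero entry. The following lemma is a form of Deuber's partition theorem \cite{deuber}.

\begin{lemma}\label{lem:ramsey}
Let $\kappa$ be a colouring of $\N_+$ with finitely many colours and let $l\geq1$. There is $u\in\N_+^l$ such that, for nonzero $a\in\{0,\dots,l\}^l$, the colour $\kappa(a\cdot u)$ depends only on $\ell(a)$.
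\end{lemma}
\begin{proof}
Fix $l$ and the number of colours. We show by induction on $m$ that there is a bound $M_m$ with the following property. For every colouring there are $u_1,\dots,u_m\leq M_m$ such that $\kappa(a\cdot u)=\kappa(a_iu_i)$ whenever $a\in\{0,\dots,l\}^m$ has its first nonzero entry in place $i$. The case $m=1$ is trivial.

Put $M=l(m-1)M_{m-1}$. Apply van der Waerden's theorem to the colouring $n\mapsto(\kappa(n),\kappa(2n),\dots,\kappa(ln))$. It gives $n$ and $d$, bounded independently of $\kappa$, such that the numbers $n+td$ with $0\leq t\leq l!\,M$ all have the same colour. Then
\[ \kappa(bn+l!\,dw)=\kappa\big(b(n+(l!\,w/b)d)\big)=\kappa(bn) \]
for $1\leq b\leq l$ and $0\leq w\leq M$. Take $u_1=n$ and $(u_2,\dots,u_m)=l!\,d\,u'$, where $u'$ is given by induction for the colouring $w\mapsto\kappa(l!\,dw)$.

Now take $m$ large, and keep $l$ of the $u_i$ for which the vectors $(\kappa(bu_i))_{1\leq b\leq l}$ agree.
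\end{proof}

\begin{definition}
For each $l$, colour $n$ by the components of $f_n^*$ in $V_1,\dots,V_l$, and let $u^{(l)}$ be given by Lemma~\ref{lem:ramsey}. Pass to a subsequence along which $f^*_{nu^{(l)}_1}$ converges for every $n$, and call the limit $c(n)\in V$. Along this subsequence,
\begin{equation}\label{eq:limit}
\lim_l f^*_{a\cdot u^{(l)}}=c(\ell(a))
\end{equation}
for every $m$ and every nonzero $a\in\N^m$, padded with zeros.

Fix an ultrafilter $\omega$ on $\N_+$ that contains the set of multiples of each positive integer. We define
\[ c_\infty:=\lim_{n\to\omega}c(n)\in V. \]
\end{definition}

For each $N$, the component of $c_\infty$ in $V_N$ equals that of $f_n^*$ for infinitely many $n$. In particular, if $f$ is an equivalence then $c_\infty$ consists of isomorphisms.

Let $\G_m$ be the groupoid of $m$--tuples of finite sets, not all empty, so that $\G_1=\G$ and $\pi_0\G_m=\N^m\setminus\{0\}$.

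\begin{lemma}\label{lem:Fm}
Let $k=\Z/N$. For each $m$ there is a map of algebras
\[ F_m\colon A_k\otimes k[\G_m]\to B_k \]
whose restriction to a point in the component $a$ induces $c(\ell(a))$ on cohomology.
\end{lemma}
\begin{proof}
The colimit over $\G$ is symmetric monoidal. Applying it to $f$ and then collapsing $\G$ to a point gives a map of algebras $A_k\otimes k[\G]\to B_k$, which restricts to $f_n$ at a set with $n$ elements. Compose this with the $E_\infty$--map
\[ \G_m\to\G,\qquad (S_1,\dots,S_m)\mapsto\coprod_i S_i\times\{1,\dots,u_i^{(l)}\}. \]
As $l$ runs through our subsequence, these composites define a map of algebras to a nonprincipal ultrapower of $B_k$. The homotopy groups of $B_k$ are finite, so the diagonal map from $B_k$ to its ultrapower is an equivalence. The resulting map to $B_k$ has the required property by \eqref{eq:limit}.
\end{proof}

\section{Averaging over finite sets}\label{sec:ring}

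We would like to integrate $F_1$ over $\G$ against a measure that is idempotent for convolution. In Section~\ref{sec:ringdef} we define the ring over which there is a universal such measure. In Sections~\ref{sec:ran} and~\ref{sec:functional} we show that this ring is large.

Fix a prime $p$. Until the end of Section~\ref{sec:padic} we write $k=\Z/p^j$. This ring is self-injective.

\subsection{The ring of averages}\label{sec:ringdef}

Let $\Surj$ be the category of finite sets, possibly empty, and surjections. Under disjoint union it is the free symmetric monoidal $\infty$--category on a nonunital commutative algebra, namely the one-point set. In particular $S\mapsto\G^S$ is a functor on $\Surj$. For $S=(S_1,\dots,S_m)$ we put $\G^S=\prod_i\G^{S_i}$.

\begin{definition}
For $\Lambda=k$ or $\Z_p$, let
\[ R_m(\Lambda):=\colim_{S\in(\Surj^m)^{\op}}C^*(\G^S;\Lambda). \]
External products make this an $E_\infty$--ring, and $R_m(k)=R_m(\Z_p)\otimes_{\Z_p}k$. We write $R$ for $R_1$. The inclusions of the factors of $\Surj^m$ give ring maps $\rho_1,\dots,\rho_m\colon R\to R_m$.
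\end{definition}

Let $W\subset\{1,\dots,m\}$ be nonempty. Take $S_i$ to be a point for $i\in W$ and empty otherwise. A function $h\colon\N_+^W\to k$ is then a class in $H^0(\G^S;k)$, and so gives an element $[h]\in\pi_0R_m(k)$. If $h(a)=\prod_{i\in W}h_i(a_i)$, then $[h]=\prod_{i\in W}\rho_i[h_i]$.

The constant function $1$ on $\N_+$ gives an element $\mu\in\pi_0R(k)$. It is idempotent, because the external square of this function is also its pullback along $\G^2\to\G$.

\begin{definition}
A \emph{coordinate} $\chi$ is a pair of classes $\alpha\in H^q(X;k)$ and $z\in H_q(Y;k)$. For $v\in V_{p^j}$ we put $\chi(v)=\langle v\alpha,z\rangle\in k$. For an $E_\infty$--ring $K$ over $k$ and a map $\varphi\colon A_k\to B_k\otimes K$, we put $\chi(\varphi)=\langle\varphi\alpha,z\rangle\in\pi_0K$.
\end{definition}

Since $k$ is self-injective, coordinates separate the points of $V_{p^j}$. Let $E_m$ be the ideal generated by $e_1,\dots,e_m$ in $k[e_1,\dots,e_m]/(e_i^2-e_i)$. It has a basis consisting of the products $e_W=\prod_{i\in W}e_i$ with $W$ nonempty.

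\begin{lemma}\label{lem:average}
There is a map of algebras $\varphi_m\colon A_k\otimes E_m\to B_k\otimes R_m(k)$ whose restriction $\varphi_W$ to $A_k\otimes e_W$ satisfies
\[ \chi(\varphi_W)=\rho_{\min W}[\chi\circ c]\prod_{i\in W,\ i>\min W}\rho_i(\mu) \]
for every coordinate $\chi$.
\end{lemma}
\begin{proof}
Let $\mathcal{C}$ be the category of functors from $(\Surj^m)^{\op}$ to $k$--modules, with Day convolution. It is the free presentably symmetric monoidal $k$--linear category on $m$ algebras $U_1,\dots,U_m$. Let $U$ be the augmentation ideal of $\bigotimes_i(1\oplus U_i)$. As an object, $U$ is the sum of the representable functors $U_W=\bigotimes_{i\in W}U_i$ over nonempty $W$.

Let $\Phi$ be the symmetric monoidal left adjoint from $\mathcal C$ to $k$--modules that sends each $U_i$ to $k[\G]$. Then $\Phi(U)=k[\G_m]$. Its right adjoint is lax symmetric monoidal and is given by $\Psi(M)(S)=C^*(\G^S;M)$. Since $B_k$ is perfect, $\Psi(B_k)\simeq B_k\otimes\Psi(k)$. So $F_m$ is adjoint to a map of algebras
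\[ A_k\otimes U\to B_k\otimes\Psi(k). \]
Now take the colimit over $(\Surj^m)^{\op}$. This is the symmetric monoidal left adjoint that sends each $U_i$ to $k$. It takes $U$ to $E_m$ and $\Psi(k)$ to $R_m(k)$, and we obtain $\varphi_m$.

By the Yoneda lemma and Lemma~\ref{lem:Fm}, $\chi(\varphi_W)$ is the class of the function $a\mapsto\chi(c(a_{\min W}))$ on $\N_+^W$. This is the stated product.
\end{proof}

\subsection{Polynomial functions on the Ran space}\label{sec:ran}

The next lemma produces a polynomial in $r$ variables whose value depends only on the set of its arguments.

\begin{lemma}\label{lem:ran}
For each $r$ there are symmetric polynomials $P_s\in\F_p[t_1,\dots,t_s]$, for $1\leq s\leq r$, such that $P_s$ is divisible by $t_1\cdots t_s$, the polynomial $P_1$ is a positive power of $t_1$, and
\[ P_s(t_1,\dots,t_{s-1},t_{s-1})=P_{s-1}(t_1,\dots,t_{s-1})\qquad(s\geq2). \]
\end{lemma}
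\begin{proof}
Suppose that two polynomials $g,h$ agree at the $\overline{\F}_p$--points common to the zero sets of ideals $\mathfrak a$ and $\mathfrak b$. By the Nullstellensatz, $(g-h)^q=a+b$ for some power $q$ of $p$ and some $a\in\mathfrak a$, $b\in\mathfrak b$. Then $g^q-a=h^q+b$ agrees with $g^q$ on the first zero set and with $h^q$ on the second. By induction, polynomial functions on finitely many closed subvarieties that agree on intersections extend to a single polynomial after being raised to a common power of $p$.

Start with $P_1=t_1$, and suppose that $P_1,\dots,P_{r-1}$ are given. On each hyperplane $t_i=t_{i'}$ of affine $r$--space take the function $P_{r-1}$ of the variables other than $t_{i'}$. On each hyperplane $t_i=0$ take the zero function. These agree on intersections, by the properties of the $P_s$. So their $q$th powers extend to a polynomial $P$, for some $q$. Let $P_r$ be the product of the $r!$ translates of $P$ under permutations of the variables, and replace $P_s$ by $P_s^{\,q\cdot r!}$ for $s<r$.
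\end{proof}

\begin{remark}\label{rem:charzero}
The lemma is false in characteristic zero for $r\geq3$. At $(t,t,t)$ the three partial derivatives of $P_3$ have a common value $b$. The partial derivatives of $P_2$ at $(t,t)$ are then $2b$ and $b$, so $b=0$ by symmetry, and $P_1$ is constant.
\end{remark}

Let $\Surj_{\leq r}$ be the full subcategory of $\Surj$ on the nonempty sets with at most $r$ elements. For such a set $S$, the ring $\pi_0k[\G^S]$ is the ideal generated by $\prod_{i\in S}t_i$ in $k[t_i:i\in S]$. Surjections act by identifying variables.

\begin{lemma}\label{lem:lift}
Given $r$ and $d$, there is $n_0\geq1$ such that for every positive multiple $n$ of $n_0$ there is an element of
\[ \pi_0\lim_{S\in\Surj_{\leq r}}\tau_{\leq d}\,k[\G^S] \]
whose component at the one-point set is $t^n$.
\end{lemma}
\begin{proof}
Let $L_i$ be the $E_\infty$--ring $\lim_S(k\oplus\tau_{\leq i}k[\G^S])$. Lift each $P_s$ to a polynomial over $k$ divisible by $t_1\cdots t_s$. The $p^{j-1}$th powers of the lifts do not depend on the choices, so they are compatible and define an element of $\pi_0L_0$.

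The maps in the Postnikov tower of a connective $E_\infty$--ring are square-zero extensions \cite[Corollary~7.4.1.28]{ha}. Applying this in the category of diagrams on $\Surj_{\leq r}$ and taking limits, we see that $L_i\to L_{i-1}$ is a square-zero extension. The obstruction to lifting an element of $\pi_0L_{i-1}$ is therefore the value of a derivation into a $k$--module. It vanishes on $p^j$th powers. Hence some power of our element lifts to $\pi_0L_d$, and so do all powers of that power. Now project away the summand $k$.
\end{proof}

\subsection{A functional on the ring of averages}\label{sec:functional}

\begin{prop}\label{prop:lambda}
There is a map of $\Z_p$--modules $\lambda\colon R(\Z_p)\to\Z_p$ whose reduction modulo $p^j$ satisfies
\[ \lambda[h]=\lim_{n\to\omega}h(n) \]
for all $j$ and all $h\colon\N_+\to\Z/p^j$.
\end{prop}
\begin{proof}
First fix $j$ and suppose that $[h]=0$ in $\pi_0R(k)$. Apart from the summand $k$ indexed by the empty set, $R(k)$ is the filtered colimit over $r$ and $d$ of
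\[ \colim_{S\in\Surj_{\leq r}^{\op}}\tau_{\geq-d}\,C^*(\G^S;k). \]
So $h$ vanishes at one of these stages. As $k$ is self-injective, $\tau_{\geq-d}C^*(\G^S;k)$ is the $k$--linear dual of $\tau_{\leq d}k[\G^S]$. Each element provided by Lemma~\ref{lem:lift} thus gives a map from that stage to $k$ that sends $h$ to $h(n)$. Hence $h$ vanishes on all multiples of $n_0$, and $\lim_\omega h=0$.

It follows that $[h]\mapsto\lim_\omega h$ is well defined on a submodule of $\pi_0R(k)$. By self-injectivity it is induced by a map $R(k)\to k$. The homotopy classes of such maps form a nonempty closed subset of the compact group $\pi_0\Hom_{\Z_p}(R(\Z_p),\Z/p^j)$. These subsets form an inverse system as $j$ varies. A point of their limit lifts to the required map to $\Z_p$.
\end{proof}

\begin{cor}\label{cor:order}
Let $\varepsilon_1,\dots,\varepsilon_m\in\pi_0R(k)$ be idempotents with $\lambda(\varepsilon_i)\neq0$ in $k$. Then $\eta=\prod_i\rho_i(\varepsilon_i)$ has additive order $p^j$ in $\pi_0R_m(k)$.
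\end{cor}
\begin{proof}
The map $\lambda$ is a natural transformation $C^*(\G^S;\Z_p)\to\Z_p$. Taking its limit over a space $Z$ gives a map
\[ C^*(\G^S\times Z;\Z_p)\to C^*(Z;\Z_p) \]
that is natural in $S$ and $Z$. Doing this in each of the $m$ variables in turn gives $\lambda_m\colon R_m(\Z_p)\to\Z_p$, which restricts to $\lambda^{\otimes m}$ on $R(\Z_p)^{\otimes m}$. Both $\lambda$ and $\lambda_m$ extend to the $p$--completions $\widehat{R}$ and $\widehat{R}_m$ of their sources.

Idempotents lift uniquely along square-zero extensions, so $\varepsilon_i$ lifts to an idempotent $\widehat\varepsilon_i\in\pi_0\widehat R$. Put $\widehat\eta=\prod_i\rho_i(\widehat\varepsilon_i)$. Then $\lambda_m(\widehat\eta)=\prod_i\lambda(\widehat\varepsilon_i)\neq0$ in $\Z_p$, so $\widehat\eta$ has infinite order.

If $p^{j-1}\eta=0$, then $p^{j-1}\widehat\eta=p^jy$ for some $y\in\pi_0\widehat{R}_m$. Multiplying by $\widehat\eta$ gives $p^{j-1}\widehat\eta\,(1-py)=0$. This is impossible because $1-py$ is a unit.
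\end{proof}

\section{Realizing the limit at a prime}\label{sec:padic}

We now turn averages into maps of spaces. Let $X\to\{X_i\}$ be the tower formed by the $i$th Postnikov sections of the $i$th stages of the Bousfield--Kan $\F_p$--tower of $X$. The $X_i$ are $p$--finite, their limit is the completion $X^\wedge_p$, and $\colim_iC^*(X_i;k)\simeq C^*(X;k)$ \cite[III.6]{bk}. So a based map $g\colon Y\to X^\wedge_p$ induces an element $g^*\in V_{p^j}$. It depends only on the image of $g$ in the profinite set
\[ \Pi:=\lim_i\pi_0\Map_*(Y,X_i), \]
and every point of $\Pi$ comes from some $g$.

The following lemma is a variant of the arguments in \cite{mandell1}. Its combination with Lemma~\ref{lem:average} was suggested by Arone's model for the Taylor tower of a mapping space \cite{arone}, which is also indexed by surjections.

\begin{lemma}\label{lem:realize}
Let $K$ be an $E_\infty$--ring over $k$ and let $\varphi\colon A_k\to B_k\otimes K$ be a map of algebras. There are orthogonal idempotents $\varepsilon_v\in\pi_0K$, indexed by $v\in V_{p^j}$ and with sum $1$, such that
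\[ \chi(\varphi)=\sum_v\chi(v)\,\varepsilon_v \]
for every coordinate $\chi$. If $\varepsilon_v\neq0$, then $v=g^*$ for some $g\colon Y\to X^\wedge_p$.
\end{lemma}
\begin{proof}
The map $\varphi$ is the same thing as a based map from $Y$ to the space of ring maps $C^*(X;k)\to K$. As a functor of $K$, the space of these is corepresented by an $E_\infty$--ring $D(X)$. It is built from copies of $C^*(X;k)$ by a finite colimit determined by the cells of $Y$. In particular $D(X)\simeq\colim_iD(X_i)$.

On $p$--finite spaces, $C^*(-;\F_p)$ takes finite limits to finite colimits of $E_\infty$--rings. This is the Eilenberg--Moore theorem; see \cite{dwyer} and \cite[Section~1.1]{dag13}. The same follows for $k$, since a map of $k$--modules is an equivalence if its base change to $\F_p$ is. Hence $D(X_i)\simeq C^*(\Map_*(Y,X_i);k)$, with the universal map induced by evaluation.

Thus $\pi_0D(X)$ is the ring of locally constant functions $\Pi\to k$, and the value of $\chi$ on the universal map is the function $g\mapsto\chi(g^*)$. Let $\varepsilon_v$ be the image in $\pi_0K$ of the characteristic function of $\{g:g^*=v\}$.
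\end{proof}

\begin{thm}\label{thm:padic}
Let $X$ and $Y$ be connected finite based complexes and let $f$ be any map of modules $\Z\otimes M_Y\to\Z\otimes M_X$. For each prime $p$ there is a map $Y\to X^\wedge_p$ that induces $c_\infty$ on cohomology with coefficients in $\Z/p^j$ for all $j$.
\end{thm}
\begin{proof}
Since $\Pi$ is compact, it is enough to treat one $j$ at a time. We regard $c(n)$ and $c_\infty$ as elements of $V_{p^j}$. We first write $c_\infty$ as a combination of the values of a single average, and then realize this combination using several variables.

Apply Lemma~\ref{lem:realize} to $\varphi_1\colon A_k\to B_k\otimes R(k)$. Split the resulting idempotents as $\varepsilon_{v,1}=\varepsilon_v\mu$ and $\varepsilon_{v,0}=\varepsilon_v(1-\mu)$. Then
\begin{equation}\label{eq:values}
[\chi\circ c]=\sum_{v,\delta}\chi(v)\,\varepsilon_{v,\delta},\qquad \mu=\sum_{v,\delta}\delta\,\varepsilon_{v,\delta}.
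\end{equation}
Apply $\lambda$. Since coordinates separate points, Proposition~\ref{prop:lambda} gives
\[ c_\infty=\sum_{v,\delta}\lambda(\varepsilon_{v,\delta})\,v,\qquad 1=\sum_v\lambda(\varepsilon_{v,1}). \]
Discard the pairs $(v,\delta)$ with $\lambda(\varepsilon_{v,\delta})=0$. For the others, lift $\lambda(\varepsilon_{v,\delta})$ to an integer $n_{v,\delta}$ in such a way that $n_{v,0}>0$ and $\sum_vn_{v,1}=1$.

Make a list $(v_1,\delta_1),\dots,(v_m,\delta_m)$ in which each remaining pair occurs $|n_{v,\delta}|$ times. Put the pairs with $\delta=1$ first, ordered so that the signs of their $n_{v,1}$ run $+,-,+,\dots,+$. Then
\begin{equation}\label{eq:list}
c_\infty=\sum_{i=1}^m v_i\prod_{i'>i}(1-2\delta_{i'}).
\end{equation}

The symmetric difference of $e_1,\dots,e_m$ is the idempotent
\[ e=\sum_{W\neq\emptyset}(-2)^{|W|-1}e_W\in E_m. \]
It defines a map of algebras $k\to E_m$. Composing with $\varphi_m$ gives a map of algebras $\varphi\colon A_k\to B_k\otimes R_m(k)$. Grouping the subsets $W$ by their least element, Lemma~\ref{lem:average} gives
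\[ \chi(\varphi)=\sum_{i=1}^m\rho_i[\chi\circ c]\prod_{i'>i}\big(1-2\rho_{i'}(\mu)\big). \]
Put $\eta=\prod_i\rho_i(\varepsilon_{v_i,\delta_i})$. By \eqref{eq:values} and \eqref{eq:list}, we have $\chi(\varphi)\,\eta=\chi(c_\infty)\,\eta$ for all $\chi$.

Finally, apply Lemma~\ref{lem:realize} to $\varphi$, obtaining idempotents $\varepsilon'_v$. By Corollary~\ref{cor:order}, $\eta$ has order $p^j$. Hence so does $\varepsilon'_v\eta$ for some $v$. For this $v$ we have
\[ \big(\chi(v)-\chi(c_\infty)\big)\,\varepsilon'_v\eta=0 \]
for all $\chi$, so $v=c_\infty$. Since $\varepsilon'_v\neq0$, it is induced by a map $Y\to X^\wedge_p$.
\end{proof}

\begin{cor}\label{cor:padic}
If $X$ and $Y$ are connected finite complexes with $\Z\otimes M_X\simeq\Z\otimes M_Y$, then $X^\wedge_p\simeq Y^\wedge_p$ for every prime $p$.
\end{cor}
\begin{proof}
Now $c_\infty$ is an isomorphism, so Theorem~\ref{thm:padic} gives a map $Y\to\{X_i\}$ that is a pro-isomorphism on mod $p$ homology. By the tower lemma \cite[III.6.4]{bk}, the limit of the $X_i$ is $Y^\wedge_p$.
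\end{proof}

\section{Approximating the limit rationally}\label{sec:rational}

By Remark~\ref{rem:charzero}, the previous argument has no direct rational analogue. In its place we forget commutativity and use the inverse of $f$. We begin with the combinatorial part.

Let $L$ and $L^+$ be finite linearly ordered sets. An \emph{alternating word} $w$ is a sequence of order-preserving injections $\iota_1,\dots,\iota_{2q+1}\colon L\to L^+$. Let $\Theta$ be a function from the $t$--element subsets of $L^+$ to the isomorphisms between two fixed objects of some category. For a $t$--element subset $\sigma\subset L$ we put
\[ w_\Theta(\sigma):=\Theta(\iota_1\sigma)\,\Theta(\iota_2\sigma)^{-1}\,\Theta(\iota_3\sigma)\cdots\Theta(\iota_{2q+1}\sigma). \]
An alternating product of an odd number of alternating words is again one.

\begin{lemma}\label{lem:word}
Let $L=\{0,\dots,r\}$ and $s\geq0$. There are $L^+$ and an alternating word $w$ such that $w_\Theta(\sigma)$ is independent of $\sigma$, for every $t\leq s$ and every such $\Theta$.
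\end{lemma}
\begin{proof}
For $s=0$ take the identity of $L$. Suppose that $L^+$ and $w$ work for $s-1$. Let $L^{++}$ be the ordered union of a left copy of $L^+$, a point $*$, and a right copy of $L^+$. Given injections $\alpha$ and $\beta$ of $L$ into the left and right copies, define
\[ E_i(x)=\begin{cases}\alpha(x)&x<i\\ *&x=i\\ \beta(x)&x>i,\end{cases}\qquad
D_i(x)=\begin{cases}\alpha(x)&x\leq i\\ \beta(x)&x>i.\end{cases} \]
Consider the alternating word $y(\alpha,\beta)=(E_0,D_0,E_1,\dots,D_{r-1},E_r)$.

Let $\sigma=\{x_1<\dots<x_t\}$ with $1\leq t\leq s$. For $i\notin\sigma$, the map $E_i$ agrees on $\sigma$ with its neighbours in the word. After cancellation,
\[ y(\alpha,\beta)_\Theta(\sigma)=\Theta(E_{x_1}\sigma)\,\Theta(D_{x_1}\sigma)^{-1}\cdots\Theta(D_{x_{t-1}}\sigma)^{-1}\,\Theta(E_{x_t}\sigma). \]
Neither $\alpha(x_t)$ nor $\beta(x_1)$ occurs on the right. So this expression has the form
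\[ \Theta'\big(\alpha(\sigma\setminus\{x_t\}),\ \beta(\sigma\setminus\{x_1\})\big) \]
for a function $\Theta'$ of two $(t-1)$--element subsets of $L^+$ that depends only on $\Theta$.

Take the alternating product of the words $y(\alpha,\beta)$ as $\alpha$ runs through $w$. By induction, its value is $\Theta''(\beta(\sigma\setminus\{x_1\}))$ for a function $\Theta''$ that depends only on $\Theta$. Now take the alternating product of these words as $\beta$ runs through $w$. By induction again, its value is independent of $\sigma$.
\end{proof}

The signs in $y(\alpha,\beta)$ are those of the Euler characteristic measure on an ordered line, as used in \cite{hss}.

Suppose now that $X$ and $Y$ are simply connected, of dimension at most $r$. Let $H_X$ and $H_Y$ be their reduced rational cohomology groups, with minimal $C_\infty$--structures modelling $A_\Q$ and $B_\Q$. They are concentrated in degrees $2,\dots,r$. So all operations, all components of $A_\infty$--morphisms, and all relations between them vanish in arities greater than $r$.

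Recall that an \emph{isotopy} is an $\infty$--morphism whose linear part is the identity. The following result is what is proved in \cite{cprw} in the course of establishing Theorem~A there.

\begin{thm}[Campos, Petersen, Robert-Nicoud and Wierstra]\label{thm:cprw}
Two $C_\infty$--structures on a chain complex over $\Q$ that are $A_\infty$--isotopic are $C_\infty$--isotopic.
\end{thm}

\begin{prop}\label{prop:rational}
Suppose that $f$ is an equivalence. For each $N$ there is an equivalence of $\Z$--modules $\gamma_N\colon A\to B$ that induces $c_\infty$ on cohomology modulo $N$, and whose effect on rational cohomology is the linear part of a $C_\infty$--isomorphism $H_X\to H_Y$.
\end{prop}
\begin{proof}
Rationalize $f$ and take its colimit over the sets of each cardinality. This gives an equivalence of weight-graded algebras $A_\Q\otimes t\Q[t]\simeq B_\Q\otimes t\Q[t]$. Represent it by a weight-preserving $A_\infty$--isomorphism
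\[ H_X\otimes t\Q[t]\to H_Y\otimes t\Q[t]. \]
Its components are maps $f_{n_1,\dots,n_s}\colon H_X^{\otimes s}\to H_Y$, and those with $s=1$ are induced by the $f_n$.

For a finite linearly ordered set $L$, let $H_X[L]$ be the nonunital $A_\infty$--category with objects $L$ and with a copy of $H_X$ as the morphisms from $x$ to $x'$ whenever $x<x'$. An $A_\infty$--functor $H_X[L]\to H_Y[L]$ that is the identity on objects has one component $H_X^{\otimes s}\to H_Y$ for each chain $x_0<\dots<x_s$ with $s\geq1$. It is an isomorphism if its linear components are. Restriction to a subset of $L$ preserves composites and inverses. For $L\subset\Z$, the maps $f_{x_1-x_0,\dots,x_s-x_{s-1}}$ are the components of such an isomorphism.

Apply Lemma~\ref{lem:word} with $L=\{0,\dots,r\}$ and $s=r+1$, and write $L^+=\{0,\dots,m\}$. Choose $n$ such that $c(n)$ and $c_\infty$ agree in $V_N$. Embed $L^+$ in $\Z$ by
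\[ x_i=n\big(u_1^{(l)}+\dots+u_i^{(l)}\big). \]
By \eqref{eq:limit}, we can take $l$ so large that every $f_{x_{i'}-x_i}$ with $i<i'$ induces $c_\infty$ modulo $N$.

We now have an isomorphism $H_X[L^+]\to H_Y[L^+]$. Pull it back along the injections in the word $w$ and take the alternating product. The result is an isomorphism $H_X[L]\to H_Y[L]$. Its restriction to $\sigma\subset L$ is $w_\Theta(\sigma)$, where $\Theta$ sends a subset of $L^+$ to the restriction of the original isomorphism. By Lemma~\ref{lem:word}, its component on a chain therefore depends only on the length of the chain. These components satisfy the relations for an $A_\infty$--morphism $H_X\to H_Y$ in arities at most $r$, and hence in all arities.

The linear part of this morphism is induced by an alternating product $\gamma_N$ of the integral equivalences $f_{x_{i'}-x_i}$. So $\gamma_N$ induces $c_\infty$ modulo $N$. Identify $H_X$ with $H_Y$ as graded vector spaces by $\gamma_N$. Our morphism becomes an $A_\infty$--isotopy, and Theorem~\ref{thm:cprw} completes the proof.
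\end{proof}

\section{The integral homotopy type}\label{sec:integral}

Rational and $p$--adic equivalences alone only place $X$ and $Y$ in the same genus. We use the congruences of Proposition~\ref{prop:rational} to go further. The method, which describes maps of spaces by points of varieties, is that of Sullivan \cite{sullivan} and Wilkerson \cite{wilkerson}. We write $\Af=\widehat{\Z}\otimes\Q$ for the finite adeles, in which $\Q$ is dense.

\subsection{Varieties of maps}

Keep the assumption that $X$ and $Y$ are simply connected of dimension at most $r$, and represent them by finite reduced simplicial sets. Let $\Gamma$ be the quotient of the Kan loop group of $X$ by a term of its lower central series. By Curtis's connectivity theorem \cite{curtis}, we can choose this term so that $X\to X':=\overline{W}\Gamma$ is an isomorphism on homotopy groups through degree $r+1$.

Each $\Gamma_n$ is a finitely generated free nilpotent group. In Mal'cev coordinates the group laws and simplicial operators are integer-valued polynomials. So we can form $\Gamma_\Lambda$ and $X_\Lambda:=\overline{W}\Gamma_\Lambda$ when $\Lambda$ is $\Z$, $\Z_p$, $\widehat\Z$ or a commutative $\Q$--algebra. We need three standard facts.

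(1) Simplicial maps $Y\to X_\Lambda$ are twisting functions, and these are determined by their values on the finitely many nondegenerate simplices. They therefore form a subset $T(\Lambda)\subset\Lambda^D$ cut out by polynomial equations that do not depend on $\Lambda$. In particular $T$ is an affine scheme over $\Q$, the subset $T(\widehat\Z)$ is open in $T(\Af)$, and $T(\Q)\cap T(\widehat\Z)=T(\Z)$. Homotopy classes are the orbits of the group $U(\Lambda)$ of gauge transformations \cite[Sections~20--21]{may}. This is a closed subgroup of a finite product of the groups $(\Gamma_\Lambda)_n$. So $U$ is a unipotent group over $\Q$ acting algebraically on $T$.

(2) The space $X_{\Z_p}$ is the $p$--completion of $X'$, and the cohomology of $X'$ modulo $p^j$ is computed by continuous cochains on $X_{\Z_p}$. Both statements follow by induction along the lower central series. Hence the map on cohomology modulo $N$ induced by a point of $T(\widehat\Z)$ is a locally constant function of that point.

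(3) Let $\mathcal{O}$ be the cosimplicial $\Q$--algebra of polynomial functions on $\overline W\Gamma$. Then $\mathcal O\to C^*(X';\Q)$ is a quasi-isomorphism, and $X_\Lambda\simeq\Map(\mathcal O,\Lambda)$ naturally in the $\Q$--algebra $\Lambda$; compare \cite[Section~2.5]{toen}. For abelian $\Gamma$ this is immediate, since $\mathcal O$ is a symmetric algebra. The general case follows by the same induction, using the Eilenberg--Moore theorem. Consequently there is a natural surjection
\[ \{C_\infty\text{--morphisms }H_X\otimes\Lambda\to H_Y\otimes\Lambda\}\longrightarrow[Y,X_\Lambda]=T(\Lambda)/U(\Lambda). \]
The linear part of a morphism is the map given by pulling back polynomial cocycles along a corresponding point of $T(\Lambda)$.

\subsection{The main theorem}

\begin{thm}\label{thm:main}
For simply connected finite based complexes $X$ and $Y$, the following are equivalent:
\begin{enumerate}
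\item $X$ and $Y$ are homotopy equivalent;
\item $M_X$ and $M_Y$ are equivalent as left $\partial_*I$--modules;
\item $\Z\otimes M_X$ and $\Z\otimes M_Y$ are equivalent as left $\Z\otimes\partial_*I$--modules.
\end{enumerate}
Moreover, given an equivalence $f$ as in \textup{(3)} and an integer $N\geq1$, there is a homotopy equivalence $Y\to X$ that agrees with $f_n$ on cohomology modulo $N$ for infinitely many $n$.
\end{thm}
\begin{proof}
Clearly (1) implies (2) and (2) implies (3). Let $f$ be an equivalence as in (3). Enlarge $N$ to a multiple that is divisible by every prime at which $X$ or $Y$ has torsion in its cohomology.

By Theorem~\ref{thm:padic}, there is a point $z\in T(\widehat\Z)=\prod_pT(\Z_p)$ that induces $c_\infty$ on cohomology with all finite coefficients. Let
\[ \widehat c\colon H_X\otimes\Af\to H_Y\otimes\Af \]
be the map that it induces adelically. After clearing denominators, a polynomial cocycle is a continuous $\widehat\Z$--valued cocycle on $X_{\widehat\Z}$. So $\widehat c$ is also the linear part attached to $z\in T(\Af)$ in fact (3). By Proposition~\ref{prop:rational}, $\widehat c$ is the limit of the maps $\gamma_{n!}$ as $n\to\infty$. These are isomorphisms of integral lattices, so $\widehat c$ is invertible and the inverses converge too.

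Let $J$ be the affine $\Q$--scheme of $C_\infty$--isomorphisms $H_X\to H_Y$. It has a rational point by Proposition~\ref{prop:rational}, so it is isomorphic to the linear algebraic group of $C_\infty$--automorphisms of $H_X$. The automorphisms with linear part the identity form a unipotent normal subgroup. Taking linear parts therefore makes $J$ a torsor under a unipotent group over a closed subvariety $\overline J$ of the variety of linear isomorphisms $H_X\to H_Y$. Since $\overline J$ is affine, this torsor is trivial. Thus
\[ J\cong\overline J\times\mathbb{A}^e \]
over $\overline J$, for some $e$.

Apply fact (3) to the tautological point of $J$ over its own coordinate ring, and choose a representative in $T$. This gives a morphism $s\colon J\to T$ such that $s(i)$ represents the homotopy class of $i$, for every $\Lambda$ and every $i\in J(\Lambda)$. Applying fact (3) again, now with $\Lambda=\Af$, we can write
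\[ z=u\cdot s(i),\qquad u\in U(\Af),\quad i\in J(\Af), \]
where $i$ has linear part $\widehat c$.

We have seen that $\widehat c$ is the limit of the points $\gamma_{n!}\in\overline J(\Q)$. Rational points are dense in the adelic points of the affine spaces $\mathbb{A}^e$ and $U$. Hence $z$ is a limit of rational points $z'=u'\cdot s(i')$ in which $i'$ has linear part some $\gamma_{n!}$. By facts (1) and (2), such a point $z'$ that is close enough to $z$ lies in $T(\Z)$ and induces $c_\infty$ modulo $N$. It is then a map $Y\to X'$, which lifts to a map $g\colon Y\to X$.

The map $g$ induces an isomorphism on mod $p$ cohomology for $p$ dividing $N$, because $c_\infty$ does. On integral cohomology modulo torsion it induces the isomorphism $\gamma_{n!}$, and this gives an isomorphism on mod $p$ cohomology at all other primes. So $g$ is a homology equivalence of simply connected complexes, and hence a homotopy equivalence. It induces $c_\infty$ modulo $N$, which agrees with $f_n^*$ for infinitely many $n$.
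\end{proof}

\begin{thebibliography}{99}

\bibitem{arone} G. Arone, \emph{A generalization of Snaith-type filtration}, Trans. Amer. Math. Soc. 351 (1999).

\bibitem{aroneching} G. Arone and M. Ching, \emph{Operads and chain rules for the calculus of functors}, Ast\'erisque 338 (2011).

\bibitem{barratt} M. G. Barratt, \emph{Twisted Lie algebras}, in Lecture Notes in Math. 658, Springer (1978).

\bibitem{blans} M. Blans, \emph{Koszul duality and Morita categories}, arXiv:2608.27450.

\bibitem{bk} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer (1972).

\bibitem{cprw} R. Campos, D. Petersen, D. Robert-Nicoud and F. Wierstra, \emph{Lie, associative and commutative quasi-isomorphism}, Acta Math. 233 (2024); arXiv:1904.03585.

\bibitem{ching} M. Ching, \emph{Bar constructions for topological operads and the Goodwillie derivatives of the identity}, Geom. Topol. 9 (2005).

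\bibitem{curtis} E. B. Curtis, \emph{Some relations between homotopy and homology}, Ann. of Math. 82 (1965).

\bibitem{deuber} W. Deuber, \emph{Partitionen und lineare Gleichungssysteme}, Math. Z. 133 (1973).

\bibitem{dwyer} W. G. Dwyer, \emph{Strong convergence of the Eilenberg--Moore spectral sequence}, Topology 13 (1974).

\bibitem{hss} N. Harman, A. Snowden and N. Snyder, \emph{The Delannoy category}, Duke Math. J. 173 (2024).

\bibitem{heuts1} G. Heuts, \emph{Lie algebras and $v_n$--periodic spaces}, Ann. of Math. 193 (2021).

\bibitem{heuts2} G. Heuts, \emph{Koszul duality and a conjecture of Francis--Gaitsgory}, arXiv:2408.06173.

\bibitem{horel} G. Horel, \emph{Binomial rings and homotopy theory}, J. Reine Angew. Math. 813 (2024).

\bibitem{dag13} J. Lurie, \emph{Derived algebraic geometry XIII: rational and $p$--adic homotopy theory} (2011).

\bibitem{ha} J. Lurie, \emph{Higher algebra} (2017).

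\bibitem{mandell1} M. A. Mandell, \emph{$E_\infty$ algebras and $p$--adic homotopy theory}, Topology 40 (2001).

\bibitem{mandell2} M. A. Mandell, \emph{Cochains and homotopy type}, Publ. Math. Inst. Hautes \'Etudes Sci. 103 (2006).

\bibitem{may} J. P. May, \emph{Simplicial objects in algebraic topology}, Van Nostrand (1967).

\bibitem{quillen} D. Quillen, \emph{Rational homotopy theory}, Ann. of Math. 90 (1969).

\bibitem{rs} B. Richter and S. Sagave, \emph{A strictly commutative model for the cochain algebra of a space}, Compos. Math. 156 (2020).

\bibitem{salvatore} P. Salvatore, \emph{Configuration operads, minimal models and rational curves}, D.Phil. thesis, Oxford (1998).

\bibitem{sullivan} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. Inst. Hautes \'Etudes Sci. 47 (1977).

\bibitem{toen} B. To\"en, \emph{Champs affines}, Selecta Math. 12 (2006).

\bibitem{wilkerson} C. Wilkerson, \emph{Applications of minimal simplicial groups}, Topology 15 (1976).

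\bibitem{yuan} A. Yuan, \emph{Integral models for spaces via the higher Frobenius}, J. Amer. Math. Soc. 36 (2023).

\end{thebibliography}

\end{document}
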